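\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\bir}{\dashrightarrow}

\title[Iitaka fibrations and chains of $\Gm$-curves]{Iitaka fibrations of affine varieties and chains of $\Gm$-curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $U$ be a smooth affine variety with non-negative logarithmic Kodaira dimension. We prove that its Iitaka fibration is the quotient of $U$ by chains of images of the multiplicative group. In particular, the Kobayashi pseudodistance vanishes on every smooth affine variety of logarithmic Kodaira dimension zero. For a log canonical pair whose interior is affine over a variety with maximal Albanese dimension, the Iitaka fibration is such a quotient followed by a fibration in abelian varieties. This extends the structure theorem of Ueno and Kawamata from finite to affine morphisms.
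\end{abstract}
\maketitle

\section{Introduction}

Let $U$ be a smooth complex variety with logarithmic Kodaira dimension $\overline\kappa(U)\ge0$. Its Iitaka fibration is defined by pluricanonical forms, and a basic problem of classification theory is to recognize the fibres in the geometry of $U$. The classical answer concerns subvarieties and finite covers of semi-abelian varieties: by Ueno \cite{Ueno} and Kawamata \cite{Ka81}, the general fibres are then birational to semi-abelian varieties. For open surfaces see \cite{Ka79}, \cite{Fujita}, and for recent work on quasi-Albanese maps see \cite{BT}, \cite{Zhu}.

The numerical side of this theory has been extended much further. Birkar and Chen \cite{BC} treated klt pairs of relative general type over a variety with maximal Albanese dimension. Hu \cite{Hu} proved abundance and the subadditivity of Kodaira dimensions for relatively abundant log canonical (lc) pairs over such a base. Proofs of both statements in general appeared this year \cite{O1}, \cite{O2}, \cite{HJL}. These results control the dimension of the Iitaka fibres, but they do not produce any image of an algebraic group inside them.

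In this paper we describe the fibres when $U$ is affine, or affine over a variety with maximal Albanese dimension. An affine variety may have no non-constant map to a semi-abelian variety, so the groups have to be constructed. We work over $\C$.

\medskip
\textbf{The Iitaka fibration of an affine variety.}
A \emph{$\Gm$-curve} is a non-constant morphism $\Gm\to U$.

\begin{thm}[see Theorem \ref{absolute}]\label{main}
Let $U$ be a smooth affine variety of dimension $n$ with $\kappa=\overline\kappa(U)\ge0$. Then two general points of a general fibre of the Iitaka fibration are joined by a chain of at most $n-\kappa$ $\Gm$-curves in $U$. Conversely, the Iitaka fibration contracts every covering family of $\Gm$-curves.
\end{thm}

The converse is easy. The first assertion is an analogue, in Kodaira dimension zero, of the rational chain connectedness of Fano manifolds \cite{Ca92}, \cite{KMM}. We assume nothing about the singularities of a minimal model or about the depth of the strata at infinity.

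\begin{cor}[=Corollary \ref{kob'}]\label{kob}
The Kobayashi pseudodistance of a smooth affine variety with $\overline\kappa=0$ vanishes identically.
\end{cor}

This is the affine case of the vanishing predicted by Campana \cite{Ca11} in Kodaira dimension zero.

\medskip
\textbf{Pairs over varieties with maximal Albanese dimension.}
We allow boundaries with standard coefficients; $\Gm$-curves of a pair are defined in Section \ref{prelim}.

\begin{thm}[=Theorem \ref{relative'}]\label{relative}
Let $a\colon(X,B)\to Z$ be a surjective morphism with connected fibres from a projective log smooth pair with standard coefficients to a normal variety. Let $(F,B_F)$ be the geometric generic fibre. Assume that

$\bullet$ $Z$ has maximal Albanese dimension,

$\bullet$ $\kappa(K_F+B_F)\ge0$, and

$\bullet$ $\lfloor B_F\rfloor$ is the support of an effective semi-ample and big divisor.

\noindent Then the Iitaka fibration of $K_X+B$ factors as $X\bir W\bir Y$, where

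(1) $X\bir W$ is the relative Iitaka fibration over $Z$, it contracts every covering $\Gm$-curve, and two general points of its general fibre are joined by a chain of $\Gm$-curves;

(2) a very general fibre of $W\bir Y$ is birational to an abelian variety.
\end{thm}

The third assumption holds on a suitable compactification whenever $X\setminus\lfloor B\rfloor$ is affine over $Z$.

\medskip
\textbf{Bend-and-break in degree zero.}
The main step needs no positivity of the boundary.

\begin{thm}[=Theorem \ref{break'}]\label{break}
Let $(X,B)$ be a projective log smooth pair with standard coefficients and $\kappa(K_X+B)\ge0$. If $h\in\C(X)$ is non-constant on a covering rational curve of $(K_X+B)$-degree zero, then $h$ is non-constant on a covering $\Gm$-curve.
\end{thm}

Here is the strategy. We fix the points where a rational curve meets $\lfloor B\rfloor$ and let a further marked point move, with fixed general image. A tree of bubbles on which $h$ varies must appear. A pluricanonical form shows that the tree sits at one of the boundary points, and that $h$ varies on a part of it which is bounded by a covering curve. A patching lemma closes up that part to a $\Gm$-curve. To deduce Theorem \ref{main} we need rational curves which avoid the singularities of a minimal model. They are constructed in Section \ref{fano} with the same patching lemma.

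Several ideas are borrowed. The use of a volume form to control degenerate curves is modelled on the skeletal curves of Keel and Yu \cite{KY}, who work on affine log Calabi--Yau varieties containing a torus. Section \ref{fano} uses reduction modulo $p$ as in Miyaoka--Mori \cite{MM}, the idea of Jovanovic, Lehmann and Riedl \cite{JLR} of breaking a curve at all fixed points at once, and Drinfeld's finite-dimensional models of arcs \cite{Dr}. Its main statement is the uniruledness part of a conjecture of Campana (see \cite{Ca11}, \cite{CLT}). For surfaces without boundary it is due to Keel and McKernan \cite{KMc}. We include a proof for lack of a reference, and claim no priority for it.

\medskip
\textbf{Reduction to klt pairs.}
The method of \cite{Hu} replaces $B$ by $B-\epsilon\lfloor B\rfloor$ or a similar boundary. The difficult case of \cite[Proposition 5.3]{Hu} is the one where this destroys pseudo-effectivity. That case has a geometric meaning.

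\begin{prop}[=Proposition \ref{crit'}]\label{crit}
Let $(X,B)$ be as in Theorem \ref{break}. Then $(X,B)$ has a covering $\Gm$-curve if and only if $K_X+B-\epsilon\lfloor B\rfloor$ is pseudo-effective for no $\epsilon>0$.
\end{prop}

Our results say nothing about Iitaka fibres which are projective Calabi--Yau varieties; see Section \ref{remark}.

\section{Preliminaries}\label{prelim}

\textbf{Pairs.}
We follow \cite{Ko13} for singularities of pairs. A boundary has \emph{standard coefficients} if
$$B=D+\Delta,\qquad D=\lfloor B\rfloor,\qquad \Delta=\sum(1-1/m_j)\Delta_j,\quad m_j\in\mathbb Z_{\ge2}.$$
A morphism from a regular integral scheme to the smooth locus of $X$ is \emph{$\Delta$-divisible} if its image is not contained in $\Supp\Delta$ and the pull-back of each $\Delta_j$ is divisible by $m_j$. A \emph{rational curve} of $(X,B)$ is a non-constant $\Delta$-divisible morphism from $\PP^1$. A \emph{$\Gm$-curve} of $(X,B)$ is a non-constant $\Delta$-divisible morphism $\Gm\to X\setminus D$.

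\medskip
\textbf{Covering curves.}
Unless stated otherwise, $k$ is an algebraically closed field containing $\C$, which we enlarge freely. A point of $X(k)$ is \emph{generic} if it lies over the generic point of $X$. A non-constant $k$-curve, viewed as a $\C$-morphism $f\colon\PP^1_k\to X$ or $\mathbb G_{m,k}\to X$, is \emph{covering} if it is dominant. Covering curves are the geometric generic members of covering families.

Let $f\colon\PP^1_k\to X$ be covering and $z\in\PP^1(k)$. Since $f$ and $z$ are defined over a finitely generated field, the valuation $\ord_z\circ f^*$ of $\C(X)$ is trivial or a multiple of $\ord_E$ for a divisor $E$ over $X$.

Let $\tau$ be a coordinate on $\PP^1_k$ and $n=\dim X$. In characteristic zero we can choose $\delta_2,\dots,\delta_n\in\Der_\C(k)$, extended by $\delta_i\tau=0$, such that $\partial_\tau,\delta_2,\dots,\delta_n$ induce a basis of $\Der_\C(\C(X),k(\tau))$. The sheaf
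$$\mathcal D=T_{\PP^1_k}\oplus\bigoplus\OO\,\delta_i$$
acts by $\C$-derivations on $\OO_{\PP^1_k}$ and on its completed local rings. It is globally generated and $H^1(\mathcal D)=0$. If $X$ is smooth, the natural map $\mathcal D\to f^*T_X$ is generically bijective, so $K_X\cdot f\le-2$. For a rational $m$-canonical form $\omega\ne0$ put
$$J_f(\omega)=\omega\big((\tau\partial_\tau\wedge\delta_2\wedge\dots\wedge\delta_n)^{\otimes m}\big)\in k(\tau)^\times .$$

\begin{lem}\label{forms}
Let $(X,B)$ be projective and log smooth with standard coefficients, let $0\ne\omega\in H^0(m(K_X+B))$, and let $f\colon\PP^1_k\to X$ be covering.

(1) $J_f(\omega)$ is regular at $0$, at $\infty$, and at every point near which $f$ is a $\Delta$-divisible map to $X\setminus D$.

(2) If $J_f(\omega)(\infty)\ne0$, then $\ord_\infty\circ f^*$ is a positive multiple of $\ord_E$, where $\omega$ has a pole of order exactly $m$ along $E$. The centre of $E$ lies in $D$.

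(3) A covering $\Gm$-curve has $(K_X+B)$-degree zero and is contracted by the Iitaka fibration.
\end{lem}

\begin{proof}
Let $x$ be a local equation of a boundary component. At $0$ and $\infty$ each of our derivations $\delta$ preserves the maximal ideal, so $\delta(f^*x)/f^*x$ is regular. At any point, if $f^*x$ has order $e\ge m_j$, then $\delta(f^*x)$ has order at least $e-1\ge e(1-1/m_j)$. This gives (1).

If $f(\infty)$ is generic, then $J_f(\omega)(\infty)=0$ because $\tau\partial_\tau$ vanishes at $\infty$. Otherwise $\ord_\infty\circ f^*=e\ord_E$ with $e>0$. If $\omega$ has order $b-m$ along $E$, then $b\ge0$ and $J_f(\omega)$ has order at least $eb$ at $\infty$. So $b=0$. As $(X,B)$ is klt outside $D$, we get (2).

For a $\Gm$-curve the computation in (1) defines a non-zero map $f^*\OO_X(m(K_X+B))\to\OO_{\PP^1_k}$. Hence this line bundle, which has the section $f^*\omega\neq0$, is trivial. This gives (3).
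\end{proof}

\textbf{Good curves.}
Let $X$ be normal and projective, and let $\Delta$ be as above. We write $X^\circ$ for the open set where both $X$ and $\Supp\Delta$ are smooth. A covering rational curve of $(X,\Delta)$ is \emph{good} if every point of its image has codimension at most one in $X$. So a good curve avoids every closed subset of codimension two defined over $\C$. In particular, it lifts along any birational map which extracts no divisors.

\begin{lem}\label{good}
If $(X,\Delta)$ has a covering rational curve with image in $X^\circ$, then it has a good curve.
\end{lem}

\begin{proof}
The curve $f$ lifts to the smooth root stack $\mathcal X$ of $(X^\circ,\Delta)$. The map $\mathcal D\to f^*T_{\mathcal X}$ is generically surjective, so $f^*T_{\mathcal X}$ is nef. Hence the evaluation $\PP^1\times\Hom(\PP^1,\mathcal X)\to\mathcal X$ is smooth along $f$. The geometric generic point of this component of $\Hom$ gives a flat morphism $\PP^1_k\to\mathcal X\to X$, which is a good curve.
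\end{proof}

The algebraic closure of a function field over $\C$ is isomorphic to $\C$, so our results apply to geometric generic fibres. A good curve of a geometric generic fibre is a good curve of the total space.

\medskip
\textbf{Trees.}
In this paragraph $k$ may have any characteristic. Put $\K=k((s))$. Let $C$ be a smooth projective curve over $k$, and let $F\colon C_\K\to X$ be a morphism to a projective variety. By semistable reduction, after a finite extension of $\K$, the map $F$ extends to a model obtained from $C_{k[[s]]}$ by successively blowing up smooth points of the special fibre. The preimage of $c\in C(k)$ is the \emph{tree at $c$}. The rational map $C_{k[[s]]}\bir X$ is undefined at $c$ exactly when this tree is not contracted.

Let $t$ be a local parameter at $c$. Each component $P$ of the tree has a coordinate
$$\tau=(t-\alpha)/s^l,\qquad \alpha\in sk[s],\quad l\ge1,$$
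and $\tau=\infty$ is the node of $P$ in the direction of $C$. The points of $C_\K$ in the closed disc $|\tau|\le1$ are those which specialize to $P\setminus\{\infty\}$ or to the subtrees attached there.

\medskip
\textbf{Patching.}
Let $f\colon\PP^1_k\to X$ be covering, and let $\tau$ be a local parameter at $z\in\PP^1(k)$. A \emph{local deformation} of $f$ at $z$ is a rational map $F_z\colon\Spec k[[\tau,s]]\bir X$ which is defined at the generic point of $\{s=0\}$ and restricts there to $f$. It need not be defined at the closed point. The \emph{trivial} one is induced by $f$.

\begin{lem}[Patching]\label{patch}
Let $X$ be a projective variety and $f\colon\PP^1_k\to X$ a covering curve. Let $S\subset\PP^1(k)$ be a non-empty finite set such that $f$ maps $O=\PP^1_k\setminus S$ to the smooth locus. Let $F_z$, $z\in S$, be local deformations. Then there is a covering curve $f'\colon\PP^1_\K\to X$ such that

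(1) $f'$ extends to a morphism near $O\subset\PP^1_{k[[s]]}$, equal to $f$ on $O$;

(2) for $z\in S$, the restriction of $f'$ to $\Spec k[[\tau,s]]$ is $F_z\circ g_z$, where $g_z$ is a $\C[[s]]$-automorphism congruent to the identity modulo $s$.
\end{lem}

\begin{proof}
We construct, by induction on $l$, automorphisms $g_z$ and a deformation $F_O$ of $f|_O$ modulo $s^l$, such that $F_O$ and $F_z\circ g_z$ agree on $\Spec k((\tau))[s]/(s^l)$. The case $l=1$ is trivial.

Since $O$ is affine and maps to the smooth locus, $F_O$ extends modulo $s^{l+1}$. At $z$ the two maps then differ by $s^l\theta_z$ with $\theta_z\in\Der_\C(\C(X),k((\tau)))$. As $f$ is covering, $\theta_z$ comes from some $\xi_z\in\mathcal D\otimes k((\tau))$. Because $H^1(\mathcal D)=0$, we can write
$$\xi_z=\eta_z+\eta,\qquad \eta_z\in\mathcal D\otimes k[[\tau]],\quad \eta\in\mathcal D(O),$$
with $\eta$ independent of $z$. Compose $g_z$ with $\exp(\pm s^l\eta_z)$ and modify $F_O$ by $\pm s^l\,df(\eta)$. With the appropriate signs the difference disappears. The process converges $s$-adically.

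Embed $X$ in $\PP^N$. Each of $F_O$ and $F_z\circ g_z$ is given by $N+1$ formal functions, not all divisible by $s$. Over $k((\tau))[[s]]$ these tuples differ by a unit. Gluing modulo each power of $s$ \cite{BL} gives a line bundle with $N+1$ sections on the formal completion of $\PP^1_{k[[s]]}$. By Grothendieck's existence theorem they are algebraic, and they define $f'$. It is covering because it specializes to $f$.
\end{proof}

The automorphisms $g_z$ need not be $k$-linear, and this is why there is no obstruction. They preserve $\Spec k[[\tau,s]][1/s]$. Thus, if $F_z$ avoids a closed subset or is $\Delta$-divisible where $s\ne0$, then so is $f'$ at the points specializing to $z$. If $F_z$ meets a closed subset only along $\{\tau=0\}$ where $s\neq0$, then $f'$ meets it in at most one such point. The latter always applies to a trivial deformation.

\section{Rational curves on log Fano pairs}\label{fano}

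\begin{thm}\label{fano-thm}
Let $(X,\Delta)$ be a projective klt pair of dimension $n\ge1$ with standard coefficients, such that $L=-(K_X+\Delta)$ is ample. Then $(X,\Delta)$ has a good curve.
\end{thm}

We first find a curve with only one bad point. Put
$$R=\bigoplus_{i\ge0}H^0(X,\lfloor iL\rfloor),\qquad V=\Spec R\subset\A^N,$$
with homogeneous coordinates of weights $w_1,\dots,w_N$. Let $\pi\colon V\setminus\{0\}\to X$ be the projection and $V^\circ=\pi^{-1}X^\circ$. The fractional part of $L$ is $\sum\Delta_j/m_j$. So near a point of $X^\circ$ where $\Delta_j=\{x=0\}$, the variety $V^\circ$ is $\{y^{m_j}=ux\}\subset X^\circ\times\A^1_y\times\mathbb G_{m,u}$. Hence $V^\circ$ is smooth. Moreover, a morphism from the spectrum of a principal ideal domain to $X^\circ$, with image not in $\Supp\Delta$, lifts to $V^\circ$ if and only if it is $\Delta$-divisible.

Let $I$ be the ideal of $V\setminus V^\circ$. Choose homogeneous equations $\varphi=(\varphi_1,\dots,\varphi_{N-n-1})$ vanishing on $V$, with a maximal Jacobian minor $\mu$ which is non-zero on $V$. Choose a homogeneous $g\in I$, non-zero on $V$, such that $V$ and $\{\varphi=0\}$ agree where $Q=\mu g$ is invertible. Fix $w$ divisible by all $w_i$ such that $wL$ is very ample. We spread all this out over a finitely generated ring $\Lambda\subset\C$, which we enlarge when needed.

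Over any algebraically closed $\Lambda$-field $k$, call an arc $\gamma\in V(k[[\tau]])$ \emph{smoothable} if it lifts to some $\tilde\gamma\in V(k[[\tau,s]])$ which maps $\{s\ne0\}$ into $V^\circ$. For $e\ge1$ let $\mathcal P_e$ be the $\Lambda$-scheme of pairs $(q,P)$, where $q(\tau)$ is monic of degree $e$ and $P$ is an $N$-tuple of polynomials of degree $<3e$, with
$$q\mid Q(P),\qquad q^3\mid\varphi(P).$$
Let $\mathcal P_e^\circ$ be the open subset where $q$ and $I(P)$ have no common root.

\begin{lem}[cf.\ \cite{Dr}]\label{finite}
Suppose $\ord Q(\gamma)=e\ge1$. Then $\gamma$ is smoothable if and only if $(\tau^e,\gamma\bmod\tau^{3e})$ lies in the closure of $(\mathcal P_e^\circ)_k$.
\end{lem}

\begin{proof}
Given $\tilde\gamma$, let $q$ be the Weierstrass polynomial of $Q(\tilde\gamma)$, and $P$ the remainder of $\tilde\gamma$ modulo $q^3$. Then $(q,P)$ is a $k[[s]]$-point of $\mathcal P_e$ with the required reduction. Its generic point lies in $\mathcal P_e^\circ$, because $(q,I(P))=(q,I(\tilde\gamma))$ contains a power of $s$.

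Conversely, a point of the closure is the reduction of a $k[[s]]$-point $(q,P)$ with generic point in $\mathcal P_e^\circ$. Write $\gamma=P|_{s=0}+\tau^{3e}\rho$ and put $P'=P+q^3\rho$. Then $P'$ reduces to $\gamma$, and $Q(P')$ is a unit times $q$. Also $\varphi(P')$ is divisible by $sq^3$, hence by $\mu(P')^2sq$. Newton's method gives $\tilde\gamma\equiv P'\bmod sq$ with $\varphi(\tilde\gamma)=0$. Now $Q(\tilde\gamma)$ is a unit times $q$. So $\tilde\gamma$ lies on $V$ and $q\in I(\tilde\gamma)$. Thus $I(\tilde\gamma)=(q,I(P))$ contains a power of $s$.
\end{proof}

\begin{prop}\label{one}
There is a covering curve $\PP^1_k\to X$ whose restriction to $\A^1_k$ is a $\Delta$-divisible map to $X^\circ$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\mathcal G$ be the set of polynomial maps $\gamma\colon\A^1\to V$ such that $\deg\gamma_i\le(n+2)w_i$, $Q(\gamma)\ne0$, $\pi\gamma$ is non-constant, and $\gamma$ is smoothable at every point. Only finitely many orders $e$ occur. After enlarging $\Lambda$, the closure of each relevant $\mathcal P_e^\circ$ commutes with passing to fibres over $\Spec\Lambda$. By Lemma \ref{finite}, $\mathcal G$ is constructible over $\Lambda$.

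Suppose that in characteristic zero the curves $\pi\gamma$, $\gamma\in\mathcal G$, are dense in $X$. Then one of them, over some $k$, is covering. Apply Lemma \ref{patch} with the trivial deformation at $\infty$, and with the deformations $\pi\tilde\gamma$ at the finitely many points where $\gamma$ leaves $\pi^{-1}(X^\circ\setminus\Supp\Delta)$. This gives the required curve.

So suppose they are not dense. After enlarging $\Lambda$, all these curves, in every characteristic, lie in a closed set $\Sigma\supset\{Q=0\}$ which is proper in each fibre of $X$ over $\Lambda$. We will contradict this in characteristic $p$.

\emph{Step 2.} Take a general complete intersection curve in $X^\circ$. A suitable ramified cover of it is a $\Delta$-divisible map $C\to X^\circ$ from a smooth projective curve, with image not in $\Sigma$. Reduce it to $k=\overline{\mathbb F}_p$ and compose with a power of Frobenius. We get such a map $f$ with $d=L\cdot f$ arbitrarily large and with fixed genus $g(C)$. Put
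$$b=\left\lfloor\frac{d+n(1-g(C))}{n+1}\right\rfloor,$$
so that $d\le(n+2)b$ for large $d$. Choose $c_1,\dots,c_b\in C$ distinct with $f(c_i)\notin\Sigma$.

In the smooth variety $\Sym^eC$, the divisors divisible by $m$ have codimension $e(1-1/m)$ when $m\mid e$. So by \cite[II.1.7]{Ko96}, the $\Delta$-divisible maps $C\to X^\circ$ which agree with $f$ at all $c_i$ form a family with a component $M\ni f$ of dimension at least
$$-K_X\cdot f+n(1-g(C))-nb-\Delta\cdot f\ge b.$$
For each $i$, the Taylor coefficients at $c_i$ are functions on $M$ which separate points. Hence we can choose successively a Taylor coefficient $u_i$ at $c_i$ so that $u_1,\dots,u_b$ are algebraically independent. Take a $\K$-point $F\colon C_\K\to X^\circ$ of $M$ at which every $u_i$ has a pole. Then $C_{k[[s]]}\bir X$ is undefined at every $c_i$.

\emph{Step 3.} We extend $\K$ finitely as needed. Let $t$ be a parameter at $c_i$. Over the principal ideal domain $k[[t,s]][1/s]$, lift $F$ to a map $\Phi$ into $V^\circ$. Using the $\Gm$-action, arrange that the coordinates of $\Phi$ lie in $k[[t,s]]$ and are not all divisible by $s$. For general $\sigma\in R_w$ let $wd_i$ be the order of $\sigma(\Phi)|_{s=0}$. It is positive, and it is the number of zeros of $F^*\sigma$ which specialize to $c_i$. So $\sum d_i\le d$, and we may fix $i$ with $d_i\le n+2$.

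The tree at $c_i$ is connected and not contracted, and its image contains $f(c_i)$. So it has a non-contracted component $P$ whose image contains $f(c_i)$. Substitute its coordinate $t=\alpha+s^l\tau$ in $\Phi$ and rescale again. We obtain $\tilde\gamma\in V(k[\tau][[s]])$ whose reduction $\gamma$ is non-zero and satisfies $\pi\gamma=F|_P$. The completions of $\tilde\gamma$ show that $\gamma$ is smoothable everywhere.

By Weierstrass preparation, $\deg\sigma(\gamma)\le wd_i$ for general $\sigma\in R_w$, hence for all $\sigma\in R_w$. Applying this to powers of the coordinates gives $\deg\gamma_j\le(n+2)w_j$. Finally, the closure of the image of $\pi\gamma$ contains $f(c_i)\notin\Sigma$. So $\gamma\in\mathcal G$ and its curve does not lie in $\Sigma$, a contradiction.
\end{proof}

We remove the last bad point by following an MMP. The next lemma handles one divisorial contraction.

\begin{lem}\label{local}
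Assume Theorem \ref{fano-thm} in dimension $<n$. Let $\phi\colon Y\to Y'$ be a birational morphism of $\Q$-factorial projective $n$-folds whose exceptional locus is a prime divisor $E$. Suppose that $(Y,E+\Delta)$ is plt with standard coefficients, $\lfloor\Delta\rfloor=0$, and that $-E$ and $-(K_Y+E+\Delta)$ are $\phi$-ample. Put $\Delta'=\phi_*\Delta$. Then there is $d\ge1$ with the following property.

Let $f$ be a covering curve of $Y$ which maps $z$ to the generic point of $E$, with $d\mid\ord_zf^*E$. After enlarging $k$, the curve $\phi f$ has a local deformation at $z$ which, where $s\ne0$, is a $\Delta'$-divisible map to $Y'^\circ$.
\end{lem}

\begin{proof}
Write $(K_Y+E+\Delta)|_E=K_E+\Delta_E$. We use the structure of plt pairs in codimension two \cite[\S3.3, \S4.1]{Ko13}. Near a point of $E$ of codimension at most one in $E$, the variety $Y$ is \'etale locally the quotient of $\A^n$ by a finite group acting diagonally on two coordinates $x,y$. Here $E$ is the image of $\{x=0\}$, on which the group acts faithfully, and $\Delta$ is the branch divisor. These charts define a smooth Deligne--Mumford stack $\mathcal Y$ over an open subset of $Y$, with a smooth divisor $\mathcal E$. The different $\Delta_E$ has standard coefficients, and $\mathcal E$ is the root stack of $(E,\Delta_E)$ outside codimension two.

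The geometric generic fibre of the Stein factorization of $(E,\Delta_E)\to\phi(E)$ is a klt log Fano pair. So $(E,\Delta_E)$ has a good curve $\psi$ contracted by $\phi$, defined over some $k'$. It lifts to $\mathcal E$, and $\psi^*T_{\mathcal E}$ is nef. Put $d=-\deg\psi^*\OO(\mathcal E)>0$.

Let $\mathcal S$ be the blow-up of the closed point of $\Spec k'[[x_1,x_2]]$, and identify its exceptional curve $P$ with the source of $\psi$. The divisors $dP$ and $\mathcal E$ define morphisms from $\mathcal S$ and $\mathcal Y$ to $[\A^1/\Gm]$. The second is smooth, and $\psi$ is a morphism over $[\A^1/\Gm]$. The obstructions to extending it to the infinitesimal neighbourhoods of $P$ lie in
$$H^1\big(P,\psi^*T_{\mathcal Y}(-\log\mathcal E)\otimes\OO(i)\big),\qquad i\ge1.$$
These groups vanish, since $\psi^*T_{\mathcal Y}(-\log\mathcal E)$ is an extension of $\psi^*T_{\mathcal E}$ by $\OO$. The resulting formal map to $Y$ algebraizes to $\Psi\colon\mathcal S\to Y$ with $\Psi^*E=dP$.

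A component of $\phi^{-1}(Y'\setminus Y'^\circ)$ other than $E$ meets $E$ in codimension at least two in $E$. So it misses $\psi(P)$, and hence $\Psi(\mathcal S)$, because all closed points of $\mathcal S$ lie on $P$. As $\phi\Psi$ contracts $P$, it descends to $\overline\Psi\colon\Spec k'[[x_1,x_2]]\to Y'$. This maps the punctured spectrum into $Y'^\circ$, and the charts show that it is $\Delta'$-divisible there.

Put $x_1=v$, $x_2=tv$ and $\ord_zf^*E=de$. We have local homomorphisms from $\widehat\OO_{Y,E}\cong\C(E)[[x]]$ to $\overline{k'(t)}[[v]]$ and to $k[[\tau]]$. In each target choose a coefficient field containing the image of $\C(E)$. Choose uniformizers $v'$ and $\tau'$ so that $x$ maps to $v'^d$ and to $\tau'^{de}$. After enlarging $k$, the first coefficient field embeds in the second over $\C(E)$. Sending $v'$ to $\tau'^e$ gives a local $\C$-homomorphism $\lambda\colon k'[[x_1,x_2]]\to k[[\tau]]$ through which $\overline\Psi$ induces $\phi f$.

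Deform $\lambda$ by keeping it on $k'$ and $x_1$, and sending $x_2$ to $\lambda(x_2)+s$. As $\lambda(x_1)$ divides $\lambda(x_2)$, the images of $x_1,x_2$ generate an ideal containing $s$. So $\{s\ne0\}$ maps to the punctured spectrum, and composing with $\overline\Psi$ gives the required deformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fano-thm}]
We use induction on $n$. Take $f$ as in Proposition \ref{one}. If $f(\infty)\in X^\circ$, which always holds for $n=1$, compose with $\tau\mapsto\tau^m$ for divisible $m$ and apply Lemma \ref{good}.

Otherwise take a log resolution $Y_0\to X$, isomorphic over $X^\circ$, on which $f(\infty)$ is the generic point of an exceptional divisor. Let $\Theta_0$ be the birational transform of $\Delta$ plus the reduced exceptional divisor. Over $X$, the divisor $K_{Y_0}+\Theta_0$ is $\Q$-linearly equivalent to an effective divisor whose components are exactly the exceptional divisors. By \cite[Theorem 3.4]{Bi}, an MMP over $X$ with scaling,
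$$(Y_0,\Theta_0)\bir\cdots\bir(Y_r,\Theta_r),$$
contracts exactly these divisors.

We claim that $(Y_j,\Theta_j-\frac1m\lfloor\Theta_j\rfloor)$ has a good curve for all $j$ and $m$. It is enough to treat large and divisible $m$. For $j=0$, compose $f$ with $\tau\mapsto\tau^m$ and use Lemma \ref{good}. A flip preserves good curves.

Suppose that $\phi\colon Y_j\to Y_{j+1}$ contracts $E\subset\lfloor\Theta_j\rfloor$. For large $m$, Lemma \ref{local} applies to the boundary $\Theta_j-\frac1m(\lfloor\Theta_j\rfloor-E)$ and gives an integer $d$. Take a good curve $f_j$ on $Y_j$ for the integer $md$. Apply Lemma \ref{patch} to $\phi f_j$, using the deformations of Lemma \ref{local} on $f_j^{-1}E$ and trivial ones at the other points of $f_j^{-1}\Supp\Theta_j$. Lemma \ref{good} then proves the claim for $j+1$.

Since $Y_r\to X$ is small, the case $j=r$ is the theorem.
\end{proof}

\section{Proof of the main theorem}\label{proof}

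\begin{thm}\label{break'}
Let $(X,B)$ be a projective log smooth pair with standard coefficients and $\kappa(K_X+B)\ge0$. If $h\in\C(X)$ is non-constant on a covering rational curve $f$ with $(K_X+B)\cdot f=0$, then $h$ is non-constant on a covering $\Gm$-curve.
\end{thm}

\begin{proof}
Fix $0\ne\omega\in H^0(m(K_X+B))$ and put $n=\dim X$. Call the points of $f^{-1}D\subset\PP^1(k)$ \emph{punctures}. Choose $p_0\in\PP^1(k)$ such that $x=f(p_0)$ is generic.

\emph{Step 1: a degeneration.} We have $\dim_f\Hom(\PP^1,X_k)\ge-K_X\cdot f+n$. The condition $f'^*D=f^*D$ lowers the dimension by at most $D\cdot f$, and $\Delta$-divisibility by at most $\Delta\cdot f$. So the maps $f'$ satisfying both form a family of dimension at least $n$. The pairs $(p,f')$ with $f'(p)=x$ therefore contain a curve through $(p_0,f)$. Let $\Gamma$ be its smooth projective model. We obtain
$$F\colon\PP^1\times\Gamma\bir X_k,\qquad p\colon\Gamma\to\PP^1,$$
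and $F$ maps the graph of $p$ to $x$.

If $p$ is constant, then $F$ is undefined at some point of the graph, by the rigidity lemma. If $p$ is non-constant, the graph is an ample divisor. It meets the general member of the pencil defined by the non-constant function $h\circ F$. As $h\circ F$ equals $h(x)$ generically on the graph, the graph contains a base point of the pencil. Since $h$ is regular at $x$, the map $F$ is undefined there too.

In either case denote this point by $(c,\gamma)$. Complete $\Gamma$ at $\gamma$ to get $F\colon\PP^1_\K\to X$. Let $t$ be a coordinate vanishing at $c$, and consider the tree at $c$. The map $F$ is $\Delta$-divisible. Among the points specializing to $c$, only $t=0$ can map to $D$, and only if $c$ is a puncture. Call a component of the tree \emph{central} if its disc contains $t=0$; we then use the coordinate $\tau=t/s^l$. The central components form a chain.

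\emph{Step 2: covering components.} Let $E$ be either $X$ itself, or a component of $D$ along which $\omega$ has a pole of order $m$. Let $\omega_E\ne0$ be $\omega$, respectively its residue, which is a log pluricanonical form on $(E,(B-E)|_E)$.

\emph{Claim. Let $P$ be a component of the tree such that $\psi=F|_P$ is a covering curve of $E$. Then $c$ is a puncture, $P$ is central, $\psi(0)$ is not a generic point of $E$, and $J_\psi(\omega_E)$ is a non-zero constant.}

Choose $\delta_2,\dots,\delta_{\dim E}\in\Der_\C(k)$ for $\psi$ as in Section \ref{prelim}. Extend them to $\K(\tau)$, acting on coefficients and killing $s$ and $\tau$. If $E\ne X$, add $\delta_n=s\partial_s$, killing $k$ and $\tau$. Put
$$\Omega=F^*\omega\big((\partial_\tau\wedge\delta_2\wedge\dots\wedge\delta_n)^{\otimes m}\big)\in\K(\tau).$$
All these derivations preserve the valuation ring of $P$ and its maximal ideal. Hence $\Omega$ lies in that ring. If $E=X$, its reduction is $\tau^{-m}J_\psi(\omega_E)$. If $E=\{x_1=0\}$ locally and $F^*x_1$ has order $e>0$ along $P$, then $\delta_n(F^*x_1)/F^*x_1$ reduces to $e$, while $\delta_n$ maps the valuation ring into its maximal ideal. So the reduction is $\pm e^m\tau^{-m}J_\psi(\omega_E)$.

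The derivations also preserve $\K[\tau]$. By the computation in Lemma \ref{forms}(1), $\Omega$ has no pole in the disc $|\tau|\le1$, except possibly at $t=0$ when $c$ is a puncture and $P$ is central. As $k[[s]][\tau]$ is normal, $\tau^{-m}J_\psi(\omega_E)$ is regular on $\A^1$, except possibly at $0$ in that case. By Lemma \ref{forms}(1), $J_\psi(\omega_E)$ is regular at $0$ and $\infty$, so it is a non-zero constant. Thus $\tau^{-m}J_\psi(\omega_E)$ does have a pole at $0$. This forces $c$ to be a puncture and $P$ to be central. It also shows that $\omega_E$ is not regular at $\psi(0)$, so $\psi(0)$ is not generic. The claim follows.

\emph{Step 3: the outermost covering component.} The tree is connected and not contracted, and its image contains $x$. So some non-contracted component passes through $x$, and it is a covering curve of $X$. By the claim $c$ is a puncture. Since $p_0$ is not a puncture, $p$ is non-constant. Therefore $h\circ F$ is undefined at $c$.

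The components which are covering curves of $X$ are central. Let $P$ be the one nearest to the original $\PP^1$, and put $\psi=F|_P$. By the claim and Lemma \ref{forms}(2), $\ord_\infty\circ\psi^*$ is a multiple of $\ord_E$, where $E$ lies over $D$ and $\omega$ has a pole of order $m$ along $E$.

Replace $X$ by a log resolution which is isomorphic over $X\setminus D$ and extracts $E$, and replace $D$ by its reduced preimage. This does not change $\Gm$-curves or the properties of $F$ used in Step 2. Enlarge the tree so that both $F$ and $h\circ F$ are morphisms. The new components are contracted in the old $X$, so $P$ keeps its defining property. Now $y=\psi(\infty)$ is a generic point of $E$.

Let $T$ be the part of the tree which lies on the side $\tau=\infty$ of $P$. It is connected or empty. We show that $F$ contracts $T$ to $y$. If not, let $P'\subset T$ be a non-contracted component nearest to $P$. Its node in the direction of $P$ maps to $y$. So $F|_{P'}$ is a covering curve of $X$ or of $E$. By the claim $P'$ is central. It then lies between $P$ and the original $\PP^1$, and that node is its point $0$. If $F|_{P'}$ covers $X$, this contradicts the choice of $P$. If it covers $E$, this contradicts the claim.

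The map $h\colon X\bir\PP^1$ is defined at $y$, so $h\circ F$ is constant on $T$. It is not constant on the whole tree. Hence either $h\circ\psi$ is non-constant, or $h\circ F$ is non-constant on a subtree attached at some $z\in P\setminus\{\infty\}$. In the second case neither $h\circ F$ nor its inverse lies in $k[[\tau-z,s]]$.

\emph{Step 4: patching.} Let $S\subset P$ consist of $0$, $\infty$, the points where subtrees are attached, and $\psi^{-1}\Supp B$. At a finite point $z\in S$ the map $F$ is a local deformation of $\psi$. Where $s\ne0$ it is $\Delta$-divisible, and it meets $D$ only along $\{\tau=0\}$. At $\infty$ take the trivial deformation. Lemma \ref{patch} gives a covering curve $f'$ which, outside two points, is a $\Delta$-divisible map to $X\setminus D$. So $f'$ is a covering $\Gm$-curve.

Suppose that $h\circ f'$ is a constant of $\K$. Then it or its inverse lies in $k[[s]]$, so $h\circ\psi$ is constant. Applying $g_z^{-1}$, we see that $h\circ F$ or its inverse lies in $k[[\tau-z,s]]$ for every finite $z\in S$. This contradicts Step 3.
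\end{proof}

Let $\mathcal I(X,B)\subset\C(X)$ be the field of functions which are constant on every covering $\Gm$-curve. The next lemma is a variant of the usual construction of rational quotients \cite[IV.4]{Ko96}.

\begin{lem}\label{chains}
Let $X\bir Y$ be a rational fibration with $\C(Y)=\mathcal I(X,B)$, of relative dimension $r$. Then two general points of a general fibre are joined by a chain of at most $r$ $\Gm$-curves.
\end{lem}

\begin{proof}
Take $k$ of infinite transcendence degree. For a generic $y\in X(k)$, consider the span of the tangent vectors at $y$ of all $\Gm$-curves through $y$. It is invariant under $\operatorname{Aut}(k/\C(y))$, and all generic points are conjugate. So it comes from a $\C(X)$-subspace $\mathcal F\subset\Der_\C\C(X)$ independent of $y$. The field of constants of $\mathcal F$ is $\C(Y)$.

Fix a generic $y_0$, and let $k_0\subset k$ be the algebraic closure of $\C(y_0)$. Given $y_j$, let $V_j$ be its closure in $X_{k_0}$. If some $\Gm$-curve through $y_j$ is not contained in $V_j$, let $y_{j+1}$ be a point on it with parameter transcendental over all the data. Then $V_j\subsetneq V_{j+1}$. All $V_j$ lie in the fibre through $y_0$, so the process stops at some $y_l$ with $l\le r$. At that point $\mathcal F$ is tangent to $V_l$.

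Thus the kernel of $\C(X)\otimes_\C k_0\to k$ defined by $y_l$ is stable under $\mathcal F\otimes1$. Take a reduced echelon basis of this kernel over $\C(X)$, with respect to a well-ordered $\C$-basis of $k_0$. Differentiating shows that its coefficients are constants of $\mathcal F$. So the kernel is generated by elements of $\C(Y)\otimes k_0$, and $V_l$ is the whole fibre. Hence $(y_0,y_l)$ is a generic pair of points in a common fibre. Spreading out the chain finishes the proof.
\end{proof}

\begin{thm}\label{absolute}
Let $(X,B)$ be a projective log smooth pair with standard coefficients and $\kappa=\kappa(K_X+B)\ge0$. Assume that $\lfloor B\rfloor=\Supp G$ for an effective semi-ample and big divisor $G$. Let $X\bir Y$ be the Iitaka fibration. Then $\mathcal I(X,B)=\C(Y)$, and two general points of a general fibre are joined by a chain of at most $\dim X-\kappa$ $\Gm$-curves.
\end{thm}

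\begin{proof}
Lemma \ref{forms}(3) gives $\C(Y)\subset\mathcal I(X,B)$. Let $h\in\C(X)\setminus\C(Y)$. By Theorem \ref{break'} and Lemma \ref{chains}, it suffices to find a covering rational curve of degree zero on which $h$ is non-constant.

Take a general effective $G'\sim_\Q G$ and a small rational $\epsilon>0$. The boundary $B^*=B-\epsilon G+\epsilon G'$ is big and klt, $B^*\ge\Delta$, and $B^*\sim_\Q B$. By \cite{BCHM}, $(X,B^*)$ has a $\Q$-factorial good minimal model $X_1$. We take $Y$ to be its ample model, so that $K_{X_1}+B_1^*\sim_\Q0/Y$. Thus $X_1$ is of Fano type over $Y$.

Let $H$ be the polar divisor of $h$ on $X_1$. It has a horizontal component, because $h$ is non-constant on the generic fibre. So $-H$ is not pseudo-effective over $Y$. By \cite[Corollary 1.3.2]{BCHM}, a $(-H)$-MMP over $Y$ ends with a Mori fibre space $X'\to T$ on which the polar divisor $H'$ of $h$ is ample over $T$.

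The pair $(X',B^{*\prime})$ is klt, hence so is $(X',\Delta')$. Moreover
$$-(K_{X'}+\Delta')\sim_\Q D'\quad\text{over }T.$$
The divisor $D'$ is big, so it is ample over $T$ as the relative Picard number is one. Theorem \ref{fano-thm}, applied to the geometric generic fibre, gives a good curve $f$ of $(X',\Delta')$ which is contracted in $T$. We have $H'\cdot f>0$, and $f$ avoids the indeterminacy locus of $h$. So $h$ is non-constant on $f$.

Finally, $X\bir X'$ extracts no divisors. Hence $f$ lifts to a rational curve of $(X,B)$ with $(K_X+B)\cdot f=(K_{X'}+B')\cdot f=0$.
\end{proof}

A smooth affine variety has a log smooth compactification on which the pull-back of the hyperplane at infinity serves as $G$. So Theorem \ref{main} follows.

\begin{cor}\label{kob'}
The Kobayashi pseudodistance of a smooth affine variety $U$ with $\overline\kappa(U)=0$ vanishes identically.
\end{cor}

\begin{proof}
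It vanishes along $\Gm$-curves, hence on a dense subset of $U\times U$, and it is continuous.
\end{proof}

\begin{thm}\label{relative'}
Theorem \ref{relative} holds.
\end{thm}

\begin{proof}
Let $X\bir W$ be the relative Iitaka fibration. Since $Z$ is not uniruled, every covering $\Gm$-curve is contracted by $a$. So (1) is Theorem \ref{absolute} for $(F,B_F)$. As seen in its proof, $K_F+B_F$ is abundant. By \cite[Theorem 1.1]{Hu} we get $\kappa(K_X+B)\ge0$. Lemma \ref{forms}(3) then gives $\C(Y)\subset\C(W)$.

For (2) we follow the argument of \cite[Section 5]{Hu}. Pass to a log resolution on which $X\to W\to Y$ are morphisms. Give coefficient one to the exceptional divisors over $D$, and coefficients close to one to the others. The log pluricanonical forms and the assumptions are unchanged.

Let $X_y$ be a very general fibre over $Y$. Let $X_y\to Z_y$ be the Stein factorization of $X_y\to Z$, and let $\Phi$ be its very general fibre. Then $Z_y$ has maximal Albanese dimension. The pair $(\Phi,B_\Phi)$ satisfies the assumptions of Theorem \ref{absolute}, so $K_\Phi+B_\Phi$ is abundant. By \cite[Theorem 1.1]{Hu}, or by \cite{O2},
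$$0=\kappa(K_{X_y}+B_{X_y})\ge\kappa(K_\Phi+B_\Phi)+\kappa(Z_y).$$
Both terms on the right are non-negative, so both vanish. By \cite{Ka81}, $Z_y$ is birational to an abelian variety. As $\kappa(K_\Phi+B_\Phi)=0$, the map $X\to W$ contracts $\Phi$. On the other hand $W$ is a variety over $Z$ and $X\to W$ has connected fibres. Hence $W_y$ is birational to $Z_y$.
\end{proof}

\section{Variants}\label{variants}

Theorem \ref{break'} also applies when the boundary has no positivity.

\begin{prop}
Let $(X,D)$ be a projective log smooth pair with $D$ reduced and $K_X+D\sim_\Q0$. Then $\mathcal I(X,D)$ is the function field of the base of the maximal rationally connected fibration of $X$. In particular, if $X$ is rationally connected, then two general points of $X\setminus D$ are joined by a chain of at most $\dim X$ $\Gm$-curves.
\end{prop}

\begin{proof}
The function field of that base consists of the functions which are constant on all covering rational curves. All these curves have degree zero, so Theorem \ref{break'} and Lemma \ref{chains} apply.
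\end{proof}

The next statement is the only one which uses the abundance theorem of \cite{O1}, \cite{HJL}. We use it in the following form: a projective lc pair with pseudo-effective log canonical divisor has a good minimal model.

\begin{prop}\label{crit'}
Let $(X,B)$ be a projective log smooth pair with standard coefficients and $\kappa(K_X+B)\ge0$. Then $(X,B)$ has a covering $\Gm$-curve if and only if $K_X+B-\epsilon D$ is pseudo-effective for no $\epsilon>0$.
\end{prop}

\begin{proof}
Let $f$ be a covering $\Gm$-curve. By Lemma \ref{forms}, $J_f(\omega)$ is a non-zero constant, $f(\infty)\in D$, and $(K_X+B)\cdot f=0$. So $K_X+B-\epsilon D$ is negative on $f$ and cannot be pseudo-effective.

Conversely, an MMP with scaling ends with a $\Q$-factorial dlt good minimal model $(X_1,B_1)\to Y$; see \cite[Theorem 1.9]{Bi}. Suppose that $D_1=\lfloor B_1\rfloor$ is vertical over $Y$. Then $K_{X_1}+B_1$ is $\Q$-linearly equivalent to an effective divisor whose support contains $D_1$. The contracted divisors lie in the fixed part of $K_X+B$. So $K_X+B$ is $\Q$-linearly equivalent to an effective divisor whose support contains $D$, contrary to the assumption.

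Hence $D_1$ has a horizontal component, and $K_{X_1}+\Delta_1$ is not pseudo-effective over $Y$. By \cite{BCHM}, an MMP for this klt pair over $Y$ ends with a Mori fibre space. Theorem \ref{fano-thm} gives a good curve in its geometric generic fibre. This lifts to a covering rational curve of $(X,B)$ of degree zero, and Theorem \ref{break'} finishes the proof.
\end{proof}

\section{A remark on the assumption on the boundary}\label{remark}

In Theorem \ref{absolute} it is not enough that $\lfloor B\rfloor$ be big. Let $V$ be a projective manifold with $K_V\sim0$ and let $L$ be ample. As in \cite[Proposition 5.3]{Hu}, consider $X=\PP(\OO_V\oplus L)$, and let $D$ be the sum of the two natural sections. Then $K_X+D\sim0$ and $D$ is big. Since $V$ is not uniruled, $\mathcal I(X,D)=\C(V)$.

So a description of the Iitaka fibres of all lc pairs would have to include projective Calabi--Yau varieties. Our method starts from rational curves and gives no information about them. Between the two extremes, Theorem \ref{break'} describes $\mathcal I(X,B)$ through rational curves of degree zero, and Proposition \ref{crit'} decides when the quotient is non-trivial. We have not determined the quotient for an arbitrary pair.

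\begin{thebibliography}{99}

\bibitem{BT} J. Baudin, S. Tirabassi, \emph{Effective characterization of semi-abelian varieties}, arXiv:2607.20296.

\bibitem{BL} A. Beauville, Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris 320 (1995).

\bibitem{Bi} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BC} C. Birkar, J. A. Chen, \emph{Varieties fibred over abelian varieties with fibres of log general type}, Adv. Math. 270 (2015).

\bibitem{Ca92} F. Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem{Ca11} F. Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu 10 (2011).

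\bibitem{CLT} Q. Chen, B. Lehmann, S. Tanimoto, \emph{Campana rational connectedness and weak approximation}, preprint, 2024.

\bibitem{Dr} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{Fujita} T. Fujita, \emph{On the topology of non-complete algebraic surfaces}, J. Fac. Sci. Univ. Tokyo 29 (1982).

\bibitem{Hu} Z. Hu, \emph{Log canonical pairs over varieties with maximal Albanese dimension}, arXiv:1801.00739.

\bibitem{HJL} Z. Hu, Y. Ji, K. Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem{JLR} E. Jovanovic, B. Lehmann, E. Riedl, \emph{Optimal bounds in bend-and-break}, preprint, 2025.

\bibitem{Ka79} Y. Kawamata, \emph{On the classification of non-complete algebraic surfaces}, Lecture Notes in Math. 732, Springer, 1979.

\bibitem{Ka81} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

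\bibitem{KMc} S. Keel, J. McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).

\bibitem{KY} S. Keel, T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

\bibitem{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka, S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem{MM} Y. Miyaoka, S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem{O1} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Orbifold and logarithmic Iitaka subadditivity}, preprint, 2026, github.com/openai/math.

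\bibitem{Ueno} K. Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem{Zhu} Y. Zhu, \emph{On quasi-Albanese morphisms for log canonical Calabi--Yau pairs II}, arXiv:2610.32782.

\end{thebibliography}

\end{document}
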